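\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tg}{\mathbf{t}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\bf Perfect Trapping of Light by Bounded Isotropic Dielectrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bounded, lossless, isotropic and non-magnetic dielectric is shown to be capable of holding a time harmonic electromagnetic field that does not radiate. The permittivity can be arbitrarily close to that of vacuum and H\"older continuous with any exponent below $1/2$. The exponent is sharp: we prove unique continuation for Maxwell's equations with every scalar permittivity of class $C^{1/2}$. Trapped fields are also shown to exist in measurable mixtures of any two distinct dielectrics. As a consequence there are isotropic photonic crystals of arbitrarily low contrast whose spectrum is not absolutely continuous. The exact modes are obtained from sub-wavelength power series whose solvability conditions determine the microstructure.
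\end{abstract}

\section{Introduction}
\label{intro}
A dielectric resonator stores light for a limited time. However a piece of glass is shaped, some energy is expected to escape as radiation. Proposals for finite bodies with modes of infinite lifetime therefore rely on material parameters that vanish or are infinite \cite{Hsu,Silveirinha}. There is a similar expectation for periodic media: a photonic crystal without defects should carry no localized waves, so that no branch of its dispersion relation is flat \cite{Kuchment}.

Both expectations are theorems for regular media. Unique continuation holds for the time harmonic Maxwell system with Lipschitz coefficients \cite{NguyenWang}. This excludes trapping by Lipschitz bodies and by a large class of piecewise Lipschitz bodies \cite{Ball}. The periodic Maxwell operator with smooth scalar coefficients has absolutely continuous spectrum \cite{Morame,Suslina}. In the other direction, compactly supported solutions exist when the permittivity and the permeability are allowed to be H\"older continuous matrices \cite{Demchenko}. The standard model of photonics has scalar permittivity and constant permeability. For this model the results above leave two questions:
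\begin{enumerate}
\item How much regularity of the permittivity is needed to prevent a bounded body from trapping light, and so to guarantee uniqueness in the scattering problem?
\item Does absolute continuity of the spectrum of a photonic crystal persist without smoothness of the permittivity, in particular for every crystal made of two materials? See \cite{Kuchment}.
\end{enumerate}

Here we answer the first question on the H\"older scale, where the threshold is exactly $1/2$. We answer the second in the negative.

Let $\eps$ be a real scalar function on $\R^3$, bounded above and below by positive constants. The electric field of a wave of frequency $\omega$ satisfies
\begin{equation}
\curl\curl E=\frac{\omega^2}{c^2}\,\eps E,
\label{maxwellomega}
\end{equation}
where $c$ is the speed of light. Measuring length in units of $c/\omega$ gives
\begin{equation}
\curl\curl E=\eps E .
\label{maxwell}
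\end{equation}
A solution is a field $E$ such that $E$ and $H=\curl E$ are locally square integrable and \eqref{maxwell} holds in the sense of distributions. Up to a constant factor $H$ is the magnetic field. A \emph{trapped mode} is a nonzero solution in $L^2(\R^3)$.

For every $\alpha<1/2$, Theorem \ref{holder} provides a compactly supported trapped mode for a permittivity of class $C^\alpha$. This permittivity equals one outside a solid torus and has as many derivatives as we wish inside it. Theorem \ref{ucp} shows that no such mode exists for $\alpha=1/2$. Theorem \ref{twophase} provides trapped modes for two materials of any contrast, and Theorem \ref{flat} gives crystals with flat bands. The two-phase geometries are only measurable. We do not decide absolute continuity for crystals with piecewise smooth interfaces, or for H\"older exponents in $[1/2,1)$.

Our local corrections use a power series like the one in the work of Chen and Lipton \cite{ChenLipton} on double negative metamaterials. They expand a Bloch wave in powers of the ratio of period to wavelength. Each order leads to an electrostatic cell problem and a solvability condition, and all of the higher solvability conditions are solved by inverting one fixed matrix. In this way quasistatic information produces exact dynamic solutions. In \cite{ChenLipton} the medium is given and the solvability conditions determine the frequency. We hold the frequency fixed and let them determine the medium. The result is Theorem \ref{correction}: where the electric field does not vanish, any small error in Maxwell's equations can be removed exactly by local changes of the field and of the scalar permittivity.

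The construction uses several known ideas. Handing a solution from one decaying mode to another, with oscillations in alternating directions, goes back to Pli\'s \cite{Plis} and Miller \cite{Miller} and was refined by Mandache \cite{Mandache}. Filonov \cite{Filonov} turned this into a compactly supported eigenfunction of a scalar operator $-\dv A\nabla$. These examples use matrix coefficients to change the decay rates of the modes. We use a scalar Bragg modulation instead, and this produces the exponent $1/2$. That fine isotropic structures approximate anisotropic media is due to Marino and Spagnolo \cite{Marino}. Our iteration with smoothing is of the kind introduced by Nash \cite{Nash}, and correcting to high order within each step is in the spirit of K\"all\'en \cite{Kallen}. The passage to two phases is a convex integration argument of the type used in \cite{AFS,DLS}. The uniqueness proof rests on a Carleman estimate with two large parameters as in \cite{IP}; we prove the case that we need.

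Finally we mention related work on the scalar conductivity equation. Jeznach \cite{Jeznach} has shown that isotropy permits unique continuation below Lipschitz regularity. Nonuniqueness in the Calder\'on problem for bounded measurable scalar conductivities is obtained in the recent preprint \cite{OpenAI}.

\section{Hertz potentials, local corrections, and the electrostatic cell problem}
\label{background}
This section formulates the local problem behind the construction and introduces the power series used to solve it. Fields are real unless stated otherwise. The ball of radius $r$ about the origin is $B_r$, and $\e_1,\e_2,\e_3$ is the standard basis.

We represent the electric field by a Hertz potential $\Pi$ and write
\[
E=\cE\Pi=\Pi+\nabla\dv\Pi .
\]
Since $\curl E=\curl\Pi$, the defect in \eqref{maxwell} is
\begin{equation}
\cR(\eps,\Pi):=\eps E-\curl\curl E=(\Delta+1)\Pi+(\eps-1)\cE\Pi .
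\label{defect}
\end{equation}
To work on balls of radius $h\leq1$ we put $\cE_hP=h^2P+\nabla\dv P$ and
\begin{equation}
\cN(\eps,E;a,P)=(\Delta+h^2)P+(\eps-1+a)\cE_hP+aE .
\label{N}
\end{equation}
For $h=1$ this is the increment $\cR(\eps+a,\Pi+P)-\cR(\eps,\Pi)$. For general $h$ it is the same increment after lengths are divided by $h$ and $P$ is divided by $h^2$. Increments add:
\begin{equation}
\cN(\eps,E;a+a',P+P')=\cN(\eps,E;a,P)+\cN(\eps+a,E+\cE_hP;a',P').
\label{add}
\end{equation}

The next theorem says that a defect of size $\delta^2$ is removed by a change in permittivity of size almost $\delta$.

\begin{theorem}
\label{correction}
For every integer $m\geq1$ and every $\beta\in(0,1)$ there is an integer $p=p(m,\beta)\geq m$ with the following property. Given $A\geq1$ there is $\delta_0>0$ such that, if $0<\delta<\delta_0$, $0<h\leq1$, and $\eps$, $E$, $R$ in $C^p(B_2)$ satisfy
\[
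\|\eps\|_{C^p}+\|E\|_{C^p}\leq A,\quad \eps,E_1,E_2,E_3\geq 1/A,\quad \|R\|_{C^p}\leq A\delta^2,\quad\supp R\subset\overline{B_1},
\]
then there are a scalar $a$ and a vector field $P$, compactly supported in $B_2$, with
\[
\cN(\eps,E;a,P)+R=0,\qquad \|a\|_{C^m}+\|P\|_{C^{m+2}}\leq\delta^{1-\beta}.
\]
\end{theorem}
\noindent The proof is completed in section \ref{convergence}. The condition on the components $E_i$ can be arranged by a rotation near any point where $E\neq0$.

We now set up the series. Fix an integer $q\geq1$ and put $J=4q+2$. For small $\eta>0$ introduce the slow variable $X=x/\eta^3$ and the fast variable $y=x/\eta^4$, so that $\eta$ is the ratio of the two scales. Suppose that $\eps$, $E$, $R$ and a cutoff $\chi$ are smooth functions of $X$, that $\eps$ and the $E_i$ are positive, and that $\chi=1$ on $\supp R$. We look for
\begin{equation}
a=\sum_{j=q}^J\eta^ja_j(X,y),\qquad P=\eta^8\sum_{j=q}^J\eta^jP_j(X,y)
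\label{series}
\end{equation}
solving
\begin{equation}
\cN(\eps,E;a,P)+\eta^{2q+1}R=0
\label{formal}
\end{equation}
through order $\eta^J$. The coefficients are trigonometric polynomials in $y$. The average over $y$ is written $\langle\cdot\rangle$, and we require $\langle P_j\rangle=0$.

Since $\nabla_x=\eta^{-4}(\nabla_y+\eta\nabla_X)$, we have $\cE_hP=\sum_{j\geq q}\eta^jF_j$, where $F_j-\nabla_y\dv_yP_j$ involves only $P_{j-1}$, $P_{j-2}$ and $P_{j-8}$. The leading operator in \eqref{formal} is
\[
L_\eps=\Delta_y+(\eps-1)\nabla_y\dv_y .
\]
It is the electrostatic operator written for a Hertz potential. Indeed, if $L_\eps P=G$ then $F=\nabla_y\dv_yP$ is a gradient and $\dv_y(\eps F-G)=0$. On the Fourier mode $e^{in\cdot y}$ with $n\neq0$ its inverse is the matrix
\begin{equation}
-\frac1{|n|^2}\Big(I-\Big(1-\frac1\eps\Big)\frac{n\otimes n}{|n|^2}\Big).
\label{inverse}
\end{equation}

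\section{Higher order cell problems and solvability conditions}
\label{higher}
The solvability conditions require division by the amplitude of the leading term, which vanishes at the edge of its support. To control this we take the amplitude to be $\chi^J$ and count powers of $\chi$.

For $k\geq0$ let $\cP_k$ be the class of finite sums of products of three factors. The first factor is $\chi^k$. The second is a monomial in $h$, $1/\eps$, $1/E_i$ and the $X$-derivatives of order $\geq0$ of $\chi$, $\eps$, $E$, $R$. The third is a trigonometric polynomial in $y$ whose coefficients do not depend on the data. Thus $\partial_X\cP_k\subset\cP_{k-1}$ for $k\geq1$, and $\cP_k\cP_l\subset\cP_{k+l}$. By \eqref{inverse}, $L_\eps^{-1}$ preserves the mean zero elements of $\cP_k$.

\begin{theorem}
\label{sequence}
There are $a_j,P_j\in\cP_{J+q-j}$, $q\leq j\leq J$, for which the left side of \eqref{formal} is a finite sum $\sum_{j>J}\eta^jT_j$. Each $T_j$ belongs to $\cP_0$ and vanishes outside $\supp\chi$.
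\end{theorem}

\begin{proof}
We take
\[
a_j=\sum_{i=1}^3\xi_{j,i}(X)\cos y_i+\langle a_j\rangle,\qquad \langle a_{2q}\rangle=\frac{\chi^{2J}}{2\eps},\qquad\langle a_j\rangle=0\ \hbox{ for } j\neq2q .
\]

\noindent Step I. \emph{The cell problems.}

The mean zero part of the coefficient of $\eta^j$ in \eqref{formal} vanishes when
\begin{equation}
L_\eps P_j=-\sum_{i=1}^3\xi_{j,i}\cos y_i\,E+G_j .
\label{cell}
\end{equation}
Here $G_j$ has mean zero and depends only on coefficients of index less than $j$, and $G_q=0$. We solve \eqref{cell} by \eqref{inverse} and find
\begin{equation}
F_j=-\frac1\eps\sum_{i=1}^3\xi_{j,i}E_i\cos y_i\,\e_i+F_j',
\label{Fj}
\end{equation}
where $F_j'$ depends only on coefficients of index less than $j$, and $F_q'=0$.

\noindent Step II. \emph{The solvability conditions.}

The terms of \eqref{N} that do not contain $a$ have mean zero. Hence the mean of \eqref{formal} vanishes at all orders below $2q$. At order $q+j$, $q\leq j\leq J$, it vanishes when
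\begin{equation}
\sum_{l=q}^j\langle a_lF_{q+j-l}\rangle+\langle a_{q+j}\rangle E+\mathbf{1}_{\{j=q+1\}}R=0 .
\label{solvability}
\end{equation}
Choose $\xi_{q,i}=\chi^J$ for $i=1,2,3$. Then $\langle a_qF_q\rangle=-\chi^{2J}E/(2\eps)$, so \eqref{solvability} holds for $j=q$. For $j>q$ the unknown $\xi_j=(\xi_{j,1},\xi_{j,2},\xi_{j,3})$ appears only in the terms $l=q$ and $l=j$. By \eqref{Fj} the condition reads
\begin{equation}
\frac{\chi^J}{\eps}\,{\rm diag}(E_1,E_2,E_3)\,\xi_j=\langle a_qF_j'\rangle+\sum_{q<l<j}\langle a_lF_{q+j-l}\rangle+\mathbf{1}_{\{j=q+1\}}R .
\label{recursion}
\end{equation}
The matrix on the left is the same at every order.

\noindent Step III. \emph{Induction.}

We have $a_q,P_q,F_q\in\cP_J$. Suppose that $a_l,P_l,F_l\in\cP_{J+q-l}$ for $l<j$. In $G_j$ and $F_j'$ the coefficient $P_{j-1}$ is differentiated once in $X$ and $P_{j-2}$ twice. The other terms come from $h^2P_{j-8}$ and the products $a_lF_{j-l}$. Therefore $G_j,F_j'\in\cP_{J+q-j}$. Since $R=\chi^{2J}R$, the right side of \eqref{recursion} lies in $\cP_{2J+q-j}$. Cancelling $\chi^J$ gives a solution $\xi_j\in\cP_{J+q-j}$, and \eqref{cell} then gives $P_j,F_j\in\cP_{J+q-j}$. All coefficients of \eqref{formal} through order $J$ now vanish, and those that remain have the stated form.
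\end{proof}

\section{Trapped modes and flat bands}
\label{results}
We now state the main results. The first three are written for \eqref{maxwell}, and a dilation transfers them to any frequency.

\begin{theorem}
\label{holder}
Let $0<\alpha<1/2$, $0<\kappa<1/2$, and let $m\geq2$ be an integer. There are an open solid torus $U\subset\R^3$ and a scalar function $\eps\in C^\alpha(\R^3)\cap C^m(U)$ with
\[
|\eps-1|\leq\kappa,\qquad \eps=1\ \hbox{ outside }U,
\]
for which \eqref{maxwell} has a nonzero solution $E\in C^m(\R^3)$ that vanishes outside $U$.
\end{theorem}

The field $E$ satisfies every radiation condition. So $\omega^2/c^2$ is an eigenvalue embedded in the continuous spectrum, and uniqueness fails in the scattering problem for this body. The restriction on $\alpha$ cannot be relaxed.

\begin{theorem}
\label{ucp}
Let $\eps$ be scalar, positive and locally of class $C^{1/2}$ on a connected open subset of $\R^3$. A solution of \eqref{maxwell} on this set that vanishes on a ball vanishes identically. In particular, if $\eps\in C^{1/2}(\R^3)$ is constant outside a bounded set, then there is no trapped mode at any nonzero frequency.
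\end{theorem}

Two materials are enough for trapping, whatever their contrast.

\begin{theorem}
\label{twophase}
Let $0<\eps_1<\eps_2$. There is a measurable function $\eps:\R^3\to\{\eps_1,\eps_2\}$ for which \eqref{maxwell} has a compactly supported trapped mode. Outside a bounded set $\eps$ may be taken equal to either value.
\end{theorem}

These theorems are proved in sections \ref{exact}, \ref{uniqueness} and \ref{mixtures} respectively.

For periodic $\eps$ the band structure is the spectrum of $M_\eps H=\curl(\eps^{-1}\curl H)$ acting on divergence free fields in $L^2(\R^3)$. A \emph{flat band} is a positive number that is a Bloch eigenvalue for every quasimomentum.

\begin{theorem}
\label{flat}
Fix a lattice in $\R^3$.
\begin{itemize}
\item For $\alpha$ and $\kappa$ as in Theorem \ref{holder} and every sufficiently large $\omega$, there is a periodic scalar $\eps\in C^\alpha(\R^3)$ with $|\eps-1|\leq\kappa$ for which $\omega^2/c^2$ is a flat band.
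\item For any $0<\eps_1<\eps_2$ there is a periodic measurable $\eps$ with values in $\{\eps_1,\eps_2\}$ that has infinitely many flat bands.
\end{itemize}
These flat bands are eigenvalues of $M_\eps$ of infinite multiplicity. In particular the spectrum is not absolutely continuous.
\end{theorem}

\begin{proof}
For large $\omega$ the rescaled torus of Theorem \ref{holder} fits inside a period cell, and we repeat the permittivity periodically. The field $H=\curl E$ is compactly supported and divergence free. It is nonzero by \eqref{maxwellomega}, and $M_\eps H=(\omega^2/c^2)H$. Its translates by lattice vectors $\gamma$ are eigenfunctions with disjoint supports, and $\sum_\gamma e^{ik\cdot\gamma}H(x-\gamma)$ is a Bloch eigenfunction for every $k$. For the second statement, place disjoint copies of the body of Theorem \ref{twophase} in the cell, with sizes decreasing to zero.
\end{proof}

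\section{An approximate mode in a solid torus}
\label{approximate}
Here we construct a field whose defect is small enough for Theorem \ref{correction}. It is a standing wave in the core of a large torus. Around the core lie infinitely many layers of finite total thickness. In each layer one evanescent wave is replaced by another of slightly larger wave number.

Fix $\nu>2$ and $\gamma_*\in(0,1)$, and let $N$ be a large even integer. For $n\geq N$ put
\[
\delta_n=\frac\nu n,\quad\gamma_N=\gamma_*,\quad\gamma_{n+1}=(1+\delta_n)\gamma_n,\quad k_n=\sqrt{1+\gamma_n^2},\quad\ell_n=\frac{\log(1/\delta_n)}{\gamma_n\delta_n}.
\]
For fixed $N$ the numbers $\gamma_n$ and $k_n$ are comparable to $n^\nu$. Since $\nu>2$, the quantity
\[
\rho=\sum_n\ell_n+\sup_nk_n\ell_n^2
\]
is finite. Because $\ell_n\geq1/(k_n\delta_n)$, we have
\begin{equation}
1/\rho\leq k_n\delta_n^2\quad\hbox{for all }n\geq N .
\label{rho}
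\end{equation}
In particular $1/\rho\leq2\delta_N^2$.

Let $(\varrho,\varphi,x_3)$ be cylindrical coordinates, and put $L=\rho^2$, $z=L\varphi$ and $\Omega=\varrho/L$. The half plane $\varrho>0$ with metric $\Omega^{-2}(d\varrho^2+dx_3^2)$ is a hyperbolic plane. Let $(r,\theta)$ be geodesic polar coordinates in it about $(L,0)$. The Euclidean metric is then
\[
\Omega^2\big(dr^2+s(r)^2d\theta^2+dz^2\big),\qquad s(r)=L\sinh(r/L).
\]
The associated orthonormal frame is $\e_r,\e_\theta,\e_z$. For $r\leq2\rho$ we have $|\Omega-1|\leq C/\rho$. For $\rho/5\leq r\leq2\rho$ and $j\geq1$, the $j$th derivatives of $\Omega$, $r/\rho$, $s(r)/\rho$ and the frame are bounded by $C_j\rho^{-j}$. For $r\leq\rho$ the same bounds hold for $\Omega$, $\e_z$ and
\[
\mathbf f_1=\cos\theta\,\e_r-\sin\theta\,\e_\theta,\qquad\mathbf f_2=\sin\theta\,\e_r+\cos\theta\,\e_\theta,
\]
which are smooth across $r=0$.

Put $r_N=\rho$, $r_{n+1}=r_n+\ell_n$ and $r_\infty=\lim r_n\leq2\rho$. The solid torus $U=\{r<r_\infty\}$ consists of the core $\{r\leq\rho\}$ and the layers $Z_n=\{r_n\leq r\leq r_{n+1}\}$. We write $k=k_n$, $\delta=\delta_n$ in $Z_n$, and $k=k_N$, $\delta=\delta_N$ in the core.

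In this section and in section \ref{exact} the notation $f=O(g)$ includes all derivatives. It means
\[
|\nabla^jf|\leq C_jk^jg\quad\hbox{for every }j\geq0 .
\]
Constants may depend on $\nu$ and $\gamma_*$, but not on $n$ or $N$. We call $f$ \emph{slow} if $f=O(1)$ and $\nabla f=O(k\delta^2)$. By \eqref{rho} the geometric quantities above are slow in the regions indicated.

\begin{theorem}
\label{approx}
For all large even $N$ there are smooth $\eps_0$ and $\Pi_0$ on $U$ and a positive weight $w$ with the following properties, where $E_0=\cE\Pi_0$ and $R_0=\cR(\eps_0,\Pi_0)$.
\begin{itemize}
\item In the layers $\eps_0=1+O(\delta)$. In the core $\eps_0=O(1)$ and $1\leq\eps_0\leq1+\gamma_*^2$.
\item $E_0=O(w)$ and $R_0=O(\delta^2w)$. Moreover $|E_0|\geq w/C$ in the core and on $\supp R_0$.
\item The values of $w$ at points within distance $1/k$ of each other are comparable, and $\sup_{Z_n}w$ decays exponentially in $n$.
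\end{itemize}
\end{theorem}

\begin{proof}
\noindent Step I. \emph{Modulated plane waves.}

Let $\Psi$ be a complex phase with $\nabla\Psi=\Omega^{-1}\zeta+O(k\delta^2)$, and put $S=|e^\Psi|$. Suppose that the complex vectors $\zeta/k$ and $k\mathbf c$ are slow. For $\Pi=\Omega^2\re(\mathbf c\,e^\Psi)$ the product rule and \eqref{rho} give
\begin{equation}
\begin{aligned}
(\Delta+1)\Pi&=\re\big[(1+\zeta\cdot\zeta)\,\mathbf c\,e^\Psi\big]+O(\delta^2kS),\\
\cE\Pi&=\re\big[(\mathbf c+(\zeta\cdot\mathbf c)\zeta)\,e^\Psi\big]+O(\delta^2kS).
\end{aligned}
\label{wkb}
\end{equation}
The dot product is bilinear.

The $n$th wave lives in $Z_{n-1}\cup Z_n$, or in the core and $Z_N$ when $n=N$. Its phase $\phi_n$, wave number $K_n$ and direction $\tg_n$ are
\[
\begin{array}{lllll}
j_n=\lfloor k_nL\rfloor,&\phi_n=j_nz/L,&K_n=j_n/L,&\tg_n=\e_z&\hbox{for even }n,\\[2pt]
j_n=\lfloor k_ns(r_n)\rfloor,&\phi_n=j_n\theta,&K_n=j_n/s(r),&\tg_n=\e_\theta&\hbox{for odd }n.
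\end{array}
\]
There is one exception: we take $\phi_N=K_Nz-\theta$. For $r\geq\rho/5$ we have $\nabla\phi_n=\Omega^{-1}K_n\tg_n+O(k\delta^2)$ in all cases. Put $\Gamma_n=(K_n^2-1)^{1/2}$. The definition of $\rho$ gives
\begin{equation}
|K_n-k_n|+|\Gamma_n-\gamma_n|\leq Ck_n\ell_n/\rho\leq C/\ell_n .
\label{rounding}
\end{equation}
Define
\[
\mathbf v_n=K_n\e_r-i\Gamma_n\tg_n,\qquad\mathbf c_n=\frac{\overline{\mathbf v}_n}{K_n^2+\Gamma_n^2}.
\]
For $\zeta=-\Gamma_n\e_r+iK_n\tg_n$, direct calculation using $K_n^2-\Gamma_n^2=1$ shows that
\begin{equation}
1+\zeta\cdot\zeta=0,\qquad\mathbf c_n+(\zeta\cdot\mathbf c_n)\zeta=\mathbf v_n .
\label{algebra}
\end{equation}

\noindent Step II. \emph{Amplitudes.}

In $Z_n$ let $u=(r-r_n)/\ell_n$. Fix $B\in C_c^\infty(2/5,3/5)$, nonnegative and symmetric about $1/2$, with $\int B=3$. Put $\sigma_n=\delta_nB(u)$ in $Z_n$ and $\sigma_n=0$ elsewhere. This function is slow because $1/\ell_n\leq k_n\delta_n$. In the layers define positive amplitudes $S_n(r)$ by
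\[
S_n'=-\Gamma_n(1+\sigma_n)S_n,\qquad S_N(\rho)=1,\qquad S_{n+1}=S_n\ \hbox{ at }u=1/2\hbox{ in }Z_n .
\]
By \eqref{rounding}, in $Z_n$ we have
\[
\Big|\log\frac{S_{n+1}}{S_n}-\log\frac1{\delta_n}\int_{1/2}^u(B-1)\Big|\leq C .
\]
Consequently
\begin{equation}
S_{n+1}\leq C\delta S_n\ \hbox{ for }u\leq\tfrac25,\qquad S_n\leq C\delta S_{n+1}\ \hbox{ for }u\geq\tfrac35,
\label{dominance}
\end{equation}
and $S_{n+1}\leq C\delta^{-3/2}S_n$ throughout $Z_n$.

We set $w=k_n(S_n+S_{n+1})$ in $Z_n$. Between the middle of $Z_{n-1}$ and the middle of $Z_n$ the amplitude $S_n$ decreases by at least the factor $e^{\gamma_n\ell_n/4}\geq e$. Since $k_n$ and $1/\delta_n$ grow polynomially, $w$ has the stated properties in the layers.

\noindent Step III. \emph{The field in a layer.}

The electric field of the $n$th wave is
\[
V_n=S_n\re(\mathbf v_ne^{i\phi_n})=S_n(K_n\cos\phi_n\,\e_r+\Gamma_n\sin\phi_n\,\tg_n).
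\]
Its additional decay in $Z_n$ is produced by the scalar modulation
\[
\eps_0=1+2b\cos2\phi_n,\qquad b=-\frac{2\Gamma_n^2\sigma_n}{K_n^2+\Gamma_n^2}.
\]
Let $\chi_+(u)$ be a smooth cutoff that vanishes near $u=0$ and equals one for $u\geq1/5$, and let $\chi_-(u)=\chi_+(1-u)$. In $Z_n$ put
\begin{equation}
\begin{aligned}
\Omega^{-2}\Pi_0={}&\chi_-S_n\re(\mathbf c_ne^{i\phi_n})+\chi_+S_{n+1}\re(\mathbf c_{n+1}e^{i\phi_{n+1}})\\
&+\frac{bS_n}{8K_n^2}\re(\mathbf v_ne^{3i\phi_n})+\frac{\eps_0-1}{4K_n^2}V_{n+1}.
\end{aligned}
\label{ansatz}
\end{equation}
The formulas in adjacent layers agree near their common boundary. By \eqref{dominance}, derivatives of the cutoffs contribute $O(\delta^2w)$ to $E_0$ and $R_0$. From \eqref{wkb}, \eqref{algebra} and \eqref{dominance} we obtain
\begin{equation}
E_0=V_n+V_{n+1}+O(\delta w).
\label{E0}
\end{equation}

Next we apply $\Delta+1$ to the four terms of $\Pi_0$. The last term is a sum of two waves with phases $\phi_{n+1}\pm2\phi_n$, and $\tg_n\cdot\tg_{n+1}=0$. The four values of $1+\zeta\cdot\zeta$ are therefore
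\[
2\Gamma_n^2\sigma_n+O(k^2\delta^2),\qquad0,\qquad-8K_n^2+O(k^2\delta),\qquad-4K_n^2 .
\]
Since $\chi_\pm=1$ on $\supp b$, it follows that
\begin{align*}
(\Delta+1)\Pi_0&=-bS_n\re\big(\overline{\mathbf v}_ne^{i\phi_n}+\mathbf v_ne^{3i\phi_n}\big)-(\eps_0-1)V_{n+1}+O(\delta^2w)\\
&=-(\eps_0-1)(V_n+V_{n+1})+O(\delta^2w).
\end{align*}
Together with \eqref{defect} and \eqref{E0} this gives $R_0=O(\delta^2w)$.

\noindent Step IV. \emph{The field in the core.}

Write $K=K_N$ and $\Gamma=\Gamma_N$; both are constant. Let the smooth functions $\chi_1$ and $\chi_2$ of $r/\rho$ increase from $0$ to $1$ on $(1/5,2/5)$ and on $(2/5,3/5)$ respectively. Put $g=\Gamma\chi_1$, continue $S_N$ into the core by $S_N'=-gS_N$, and set $w=k_NS_N$. Define
\[
\eps_0=K^2-g^2,\qquad\Pi_0=\Omega^2S_N\re(\mathbf c\,e^{i\phi_N}),
\]
\[
\mathbf c=(1-\chi_2)(K\e_r-iK\e_\theta-ig\e_z)+\chi_2\mathbf c_N .
\]
This joins smoothly to \eqref{ansatz}. For $r\leq\rho/5$ it is the circularly polarized standing wave
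\[
\Pi_0=\Omega^2S_NK(\cos Kz\,\mathbf f_1+\sin Kz\,\mathbf f_2),
\]
which is smooth at $r=0$. There we use \eqref{wkb} with the phase $Kz$ in place of $\phi_N$.

Throughout the core $\zeta=-g\e_r+iK\e_z$. Thus $1+\zeta\cdot\zeta=1-\eps_0$, and
\[
E_0=S_N\big(K\cos\phi_N\,\e_r+(1-\chi_2)K\sin\phi_N\,\e_\theta+g\sin\phi_N\,\e_z\big)+O(\delta^2w).
\]
Where $\eps_0\neq1$ we have $\chi_2=0$ and $\zeta\cdot\mathbf c=0$. So the leading terms in \eqref{defect} cancel, and $R_0=O(\delta^2w)$. At each point either $\chi_2=0$ or $g=\Gamma$, and hence $|E_0|\geq w/C$ for large $N$.

\noindent Step V. \emph{Removing the defect near the zeros of the field.}

In $Z_n$ the map $(\theta,z)\mapsto(\phi_n,\phi_{n+1})$ is a covering of tori. The set on which $(\phi_n,\phi_{n+1})$ is within distance one of $\pi\mathbb Z^2$ is therefore a finite union of disjoint tubes. In each tube we use the coordinates $t=k_nr$ and $x'$, where $x'$ is the displacement of $(\phi_n,\phi_{n+1})$ from the nearest point of $\pi\mathbb Z^2$. The \emph{inner tube} is $\{|x'|<1/2,\ 2/5<u<3/5\}$.

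We claim that $|E_0|\geq w/C$ outside the inner tubes. We have $\Gamma_nS_n\leq|V_n|\leq K_nS_n$, and $\Gamma_n/K_n$ is bounded below. So \eqref{E0} proves the claim wherever one amplitude is less than a small fixed multiple of the other. By \eqref{dominance} this covers $u\notin(2/5,3/5)$. Where the amplitudes are comparable, the components of $E_0$ along $\tg_n$ and $\tg_{n+1}$ give
\[
|E_0|\geq C^{-1}w\big(|\sin\phi_n|+|\sin\phi_{n+1}|\big)-C\delta w ,
\]
and the claim follows.

It remains to make $R_0$ vanish in the inner tubes. Put $c_n=\gamma_n/k_n$. Then $c_n^2+k_n^{-2}=1$ and $\partial_t\log w=-c_n+O(\delta)$. The gradients of the tube coordinates, divided by $k_n$, form an orthonormal frame up to $O(\delta_N)$ and are slow. For a vector field $Q$ written in Cartesian components we conclude that
\[
\cR(\eps_0,k_n^{-2}wQ)=w(\mathcal L+\mathcal K)Q,\qquad\mathcal L=\partial_t^2-2c_n\partial_t+\Delta_{x'}+1 .
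\]
Here $\mathcal K$ is a second order matrix operator. The $j$th derivatives of its coefficients in $(t,x')$ are bounded by $C_j\delta_N$ for $j\geq0$. We multiply these coefficients and $R_0/w$ by a cutoff in $u$ that equals one on $[1/5,4/5]$ and is supported in $(0,1)$. We then extend them by zero to the cylinder $\R\times\{|x'|<1\}$.

The positive function $2-|x'|^2$ satisfies $\mathcal L(2-|x'|^2)\leq-2$. By the maximum principle and Schauder theory \cite[Chapters 3 and 6]{GT}, $\mathcal L$ is an isomorphism from the bounded $C^{2,1/2}$ functions on the cylinder with zero boundary values onto the bounded $C^{0,1/2}$ functions. The norm of the inverse is bounded uniformly for $0\leq c_n\leq1$. For large $N$ a Neumann series therefore solves $(\mathcal L+\mathcal K)Q=-R_0/w$ with $\|Q\|_{C^{2,1/2}}\leq C\delta_n^2$. Interior estimates for this elliptic system bound the $j$th derivatives of $Q$ in $(t,x')$ by $C_j\delta_n^2$ on $|x'|\leq3/4$.

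Let $\psi$ be a cutoff equal to one on the inner tube and supported in $\{|x'|<3/4,\ 1/5<u<4/5\}$. We add $k_n^{-2}w\psi Q$ to $\Pi_0$ in every tube. This changes $E_0$ and $R_0$ by $O(\delta^2w)$, and the new defect vanishes in the inner tubes.
\end{proof}

\section{Convergence of the local corrections}
\label{convergence}
We now prove Theorem \ref{correction}. The data are smoothed, the truncated series \eqref{series} is added, and the process is repeated with $\eta$ replaced by $\eta^2$. Constants in this section depend only on $q$ and $A$, and $J=4q+2$ as before.

\noindent Step I. \emph{One correction.}

\begin{lemma}
\label{onestep}
Let $\eta$ be sufficiently small. Suppose that $\eps,E,R\in C^J(B_2)$, that $\eps,E_i\geq1/(2A)$, that $\supp R\subset\overline{B_d}$ with $1\leq d\leq3/2$, and that
\begin{equation}
|\nabla^j\eps|+|\nabla^jE|\leq2A\eta^{-2j},\qquad|\nabla^jR|\leq\eta^{2q+1-2j},\qquad0\leq j\leq J .
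\label{hyp}
\end{equation}
Then there are smooth $a$ and $P$ such that $a$, $P$ and $R'=R+\cN(\eps,E;a,P)$ are supported in $\overline{B_{d+3\eta^3}}$ and
\begin{align}
|\nabla^ja|+|\nabla^j\cE_hP|+\eta^{-8}|\nabla^jP|&\leq C_j\eta^{q-4j},&&j\geq0,\label{increments}\\
|\nabla^jR'|&\leq(\eta^2)^{2q+1-2j},&&0\leq j\leq J .\label{newdefect}
\end{align}
\end{lemma}

\begin{proof}
Fix a function in $C_c^\infty(B_1)$ with integral one and vanishing moments of orders $1,\ldots,J$. Let $f^\flat$ be the convolution of $f$ with this function rescaled to length $\eta^3$. Taylor's formula and \eqref{hyp} give, on $B_{7/4}$ and for $j\leq J$,
\begin{equation}
|\nabla^j(\eps-\eps^\flat)|+|\nabla^j(E-E^\flat)|+\eta^{-2q-1}|\nabla^j(R-R^\flat)|\leq C\eta^{3(J-j)-2J}=C\eta^{J-3j}.
\label{mollify}
\end{equation}
In particular $\eps^\flat,E_i^\flat\geq1/(4A)$.

As functions of $X=x/\eta^3$, the fields $\eps^\flat$, $E^\flat$ and $\eta^{-2q-1}R^\flat$ have derivatives of each order bounded independently of $\eta$. The same is true of a suitable cutoff $\chi$ equal to one on $B_{d+\eta^3}$ and supported in $B_{d+3\eta^3}$. We apply Theorem \ref{sequence} to these data and define $a$ and $P$ by \eqref{series}. Each element of $\cP_0$ has bounded derivatives in $(X,y)$. This proves \eqref{increments} and
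\[
\big|\nabla^j\big(\cN(\eps^\flat,E^\flat;a,P)+R^\flat\big)\big|\leq C_j\eta^{J+1-4j}.
\]
Now
\[
R'=\big(\cN(\eps^\flat,E^\flat;a,P)+R^\flat\big)+(R-R^\flat)+(\eps-\eps^\flat)\cE_hP+a(E-E^\flat).
\]
By \eqref{increments} and \eqref{mollify} we have $|\nabla^jR'|\leq C\eta^{J+1-4j}$ for $j\leq J$. Since $J=2(2q+1)$, this implies \eqref{newdefect} when $C\eta\leq1$.
\end{proof}

\noindent Step II. \emph{Iteration.}

Choose $q>4m$ so large that $2(q-4m)/(2q+1)>1-\beta$, and put $p=J$. Let $\eta_0=(A\delta^2)^{1/(2q+1)}$ and $\eta_{s+1}=\eta_s^2$. The data of Theorem \ref{correction} satisfy \eqref{hyp} with $\eta=\eta_0$. At stage $s$ we apply Lemma \ref{onestep} with $\eta=\eta_s$ to obtain $a^{(s)}$ and $P^{(s)}$, and we replace $(\eps,E,R)$ by $(\eps+a^{(s)},E+\cE_hP^{(s)},R')$.

The hypotheses are reproduced when $\delta_0$ is small. For the defect this is \eqref{newdefect}. After stage $s$,
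\[
|\nabla^j\eps|+|\nabla^jE|\leq A+C\sum_{l\leq s}\eta_l^{q-4j}\leq2A\eta_{s+1}^{-2j},\qquad j\leq J .
\]
The lower bounds decrease in total by at most $C\sum\eta_l^q\leq1/(2A)$. The radius of the support grows in total by $3\sum\eta_l^3\leq1/2$.

\noindent Step III. \emph{Summation.}

By \eqref{increments},
\[
\sum_s\big(\|a^{(s)}\|_{C^m}+\|P^{(s)}\|_{C^{m+2}}\big)\leq C\eta_0^{q-4m}\leq\delta^{1-\beta}
\]
for small $\delta_0$. Let $a=\sum a^{(s)}$ and $P=\sum P^{(s)}$. By \eqref{add}, the value of $R+\cN(\eps,E;\cdot\,,\cdot)$ on a partial sum is the defect at the next stage, which tends to zero uniformly. Hence $R+\cN(\eps,E;a,P)=0$, and Theorem \ref{correction} is proved.

\section{The exact trapped mode}
\label{exact}
In this section we prove Theorem \ref{holder}. Since $\alpha<1/2$, we can choose $\nu>2$ and $\beta>0$ with
\begin{equation}
\nu\alpha\leq1-\beta .
\label{exponents}
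\end{equation}
Choose $\gamma_*^2\leq\kappa/2$ and take $\eps_0$, $\Pi_0$ from Theorem \ref{approx}. The integer $N$ is fixed last.

\noindent Step I. \emph{Localization of the defect.}

On $\supp R_0$ we have $|E_0|\geq w/C$, and everywhere $|\nabla E_0|\leq Ckw$. So there is $c_0\in(0,1/2)$, independent of $N$, such that $|E_0-E_0(x)|\leq|E_0(x)|/10$ on $B(x,2h(x))$ whenever $x\in\supp R_0$ and $h(x)=c_0/k(x)$. The layers are much thicker than $1/k$. Hence these balls lie in $U$, and two balls that meet have comparable values of $k$, $\delta$ and $w$.

Choose a maximal set of points $x_i\in\supp R_0$ for which the balls $B(x_i,h_i/8)$ are disjoint, where $h_i=h(x_i)$. The balls $B(x_i,h_i/2)$ cover $\supp R_0$. The balls $B(x_i,2h_i)$ form a locally finite family in $U$, and each meets a bounded number of the others. They can therefore be divided into $M$ families of pairwise disjoint balls, where $M$ is an absolute constant. A partition of unity gives $R_0=\sum_iR^{(i)}$ with $\supp R^{(i)}\subset B(x_i,h_i)$ and $R^{(i)}=O(\delta^2w)$.

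\noindent Step II. \emph{Removal of the defect.}

We rescale $B(x_i,2h_i)$ to $B_2$, divide the fields by $|E_0(x_i)|$, and rotate so that $E_0(x_i)$ points along $(1,1,1)$. Each component of the rescaled field exceeds $1/3$. For every $p$, the rescaled $\eps_0$ and $E_0$ are bounded in $C^p$, and the rescaled $R^{(i)}$ has $C^p$ norm at most $C_p\delta(x_i)^2$. These bounds do not depend on $i$ or $N$.

Put $m_M=m$ and $m_{l-1}=p(m_l,\beta)$ for $l=M,\ldots,1$. We treat the families in turn. On each ball of the $l$th family we apply Theorem \ref{correction}, with $m_l$ in place of $m$, to the current permittivity, the current field and $R^{(i)}$. By \eqref{add} this removes $R^{(i)}$ from the defect and leaves the rest of the defect unchanged.

In the rescaled variables of any one ball, the corrections from the earlier families change $\eps$ and $E$ by at most $C\delta^{1-\beta}$ in $C^{m_{l-1}}$. So for large $N$ the hypotheses of Theorem \ref{correction} hold at every application, with one constant $A$ and with $\delta\leq\delta_N<\delta_0$.

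After $M$ rounds we have $\eps\in C^m(U)$ and $\Pi\in C^{m+2}(U)$ with $\cR(\eps,\Pi)=0$. The field $E=\cE\Pi$ solves \eqref{maxwell} in $U$, and
\begin{equation}
|\nabla^j(\eps-\eps_0)|+w^{-1}|\nabla^j(E-E_0)|\leq Ck^j\delta^{1-\beta},\qquad j\leq m .
\label{final}
\end{equation}
We fix $N$ so large that $|\eps-1|\leq\kappa$ and $E\neq0$ in the core.

\noindent Step III. \emph{Behavior at the surface.}

Set $\eps=1$ and $E=0$ outside $U$. For $j\leq m$ we have $|\nabla^jE|\leq Ck_n^jw$ in $Z_n$, and this tends to zero as $n\to\infty$. Thus $E\in C^m(\R^3)$, and \eqref{maxwell} holds in all of $\R^3$.

In $Z_n$, Theorem \ref{approx}, \eqref{exponents} and \eqref{final} give
\[
|\eps-1|+k_n^{-1}|\nabla\eps|\leq C\delta_n^{1-\beta}\leq C'k_n^{-\alpha},
\]
where $C'$ may depend on $N$. Let $x\in Z_n$, and let $\tilde x$ lie in a layer of index at least $n$ or outside $U$. We use the gradient bound if $|x-\tilde x|\leq1/k_n$ and the bound on $|\eps-1|$ otherwise. In both cases $|\eps(x)-\eps(\tilde x)|\leq C''|x-\tilde x|^\alpha$. Since $\eps$ is $C^1$ on a neighborhood of the core, $\eps\in C^\alpha(\R^3)$. This proves Theorem \ref{holder}.

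\section{Mixtures of two dielectrics}
\label{mixtures}
Next we prove Theorem \ref{twophase}. A dilation multiplies $\eps$ by a constant, so we may assume $\eps_1<1<\eps_2$. Theorem \ref{holder} gives a compactly supported mode $E^0$ with a continuous permittivity $\eps^0$ taking values in $(\eps_1,\eps_2)$. Put $H^0=\curl E^0\not\equiv0$, $D^0=\eps^0E^0$ and $V=\{E^0\neq0\}$.

For $P\in C_c^\infty(V;\R^3)$ the fields
\[
E=E^0+\cE P,\qquad H=H^0+\curl P,\qquad D=D^0+\curl\curl P
\]
satisfy $\curl E=H$ and $\curl H=D$. We make the invertible linear change of variables
\[
Y=(u,v)=(\eps_2E-D,\ D-\eps_1E),
\]
so that $(\eps_2-\eps_1)E=u+v$ and $(\eps_2-\eps_1)D=\eps_1u+\eps_2v$. Our aim is to make $d(Y)=\min\{|u|,|v|\}$ vanish almost everywhere. Introduce the open set
\[
\mathcal U=\Big\{(u,v):\ u\cdot v>\frac{2\sqrt{\eps_1\eps_2}}{\eps_1+\eps_2}\,|u||v|\Big\},
\]
and call $P$ \emph{admissible} if $Y(x)\in\mathcal U$ for all $x\in V$. The choice $P=0$ is admissible. On $\mathcal U$ we have $|Y|^2\leq CE\cdot D$, and $Y=0$ outside $V$. So for admissible $P$,
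\begin{equation}
\|Y\|_{L^2}^2\leq C\int E\cdot D=C\|H\|_{L^2}^2 .
\label{energy}
\end{equation}

\noindent Step I. \emph{A lamination direction.}

Let $Y=(u,v)\in\mathcal U$, and let $\hat u$, $\hat v$ be the unit vectors along $u$, $v$. By the definition of $\mathcal U$ the equation
\[
\eps_2\xi^2-(\eps_1+\eps_2)(\hat u\cdot\hat v)\,\xi+\eps_1=0
\]
has a root $\xi\in(0,1)$. Put $\bar Y=\frac12d(Y)(\hat u,-\xi\hat v)$. Then $|\bar Y|\geq d(Y)/2$. The segment $Y+[-1,1]\bar Y$ lies in $\mathcal U$, because the directions of $u$ and $v$ do not change along it.

The equation for $\xi$ says that the pair $(\bar E,\bar D)$ corresponding to $\bar Y$ satisfies $\bar E\cdot\bar D=0$. Choose a unit vector $n$ orthogonal to $\bar D$ such that $\bar E$ is a multiple of $n$. For a cutoff $\psi$ let
\begin{equation}
P^\lambda=\lambda^{-2}\psi\,(\bar D-\bar E)\cos(\lambda n\cdot x).
\label{laminate}
\end{equation}
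Adding $P^\lambda$ changes $Y$ by $\psi\bar Y\cos(\lambda n\cdot x)$, up to an error of at most $C/\lambda$. It changes $H$ by at most $C/\lambda$.

\noindent Step II. \emph{One lamination.}

Let $P$ be admissible. Every $x\in V$ is the center of arbitrarily small closed balls in $V$ on which $d(Y)\leq2d(Y(x))$ and on which $Y+[-1,1]\bar Y(x)$ stays in a compact subset of $\mathcal U$. By Vitali's theorem, finitely many disjoint such balls carry half of $\int d(Y)^2$. In each of them we add \eqref{laminate}, where $0\leq\psi\leq1$ is supported in the ball and equals one on half of its volume.

For large $\lambda$ the new potential is admissible, and the increment $Y'$ of $Y$ satisfies
\begin{equation}
\|Y'\|_{L^2}^2\geq c_1\int d(Y)^2
\label{gain}
\end{equation}
with an absolute constant $c_1>0$. As $\lambda\to\infty$, $Y'$ tends to zero weakly in $L^2$, and the increment of $H$ tends to zero strongly.

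\noindent Step III. \emph{Passage to the limit.}

We repeat Step II to obtain fields $Y^j$, $H^j$ and increments $Y'_j=Y^{j+1}-Y^j$. At each stage we take $\lambda$ so large that
\[
\|H^{j+1}-H^j\|_{L^2}\leq2^{-j-2}\|H^0\|_{L^2},\qquad|(Y_i',Y_j')_{L^2}|\leq2^{-i-j}\quad\hbox{for }i<j .
\]
Then $H^j$ converges in $L^2$ to a nonzero field $H$. By \eqref{energy} the sequence $Y^j$ is bounded in $L^2$. The almost orthogonality of its increments gives $\sum\|Y_j'\|_{L^2}^2<\infty$ and shows that $Y^j$ converges in $L^2$ to some $Y$. By \eqref{gain}, $d(Y)=0$ almost everywhere.

The limit fields have compact support and satisfy $\curl E=H\neq0$ and $\curl H=D$. At almost every point $D=\eps_1E$ or $D=\eps_2E$. This defines $\eps$ where $E\neq0$, and either value may be assigned elsewhere. Theorem \ref{twophase} is proved.

\section{Unique continuation at the exponent $1/2$}
\label{uniqueness}
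We finish by proving Theorem \ref{ucp}. The permittivity is smoothed at the scale of the Carleman parameter. Because it is scalar, the smoothed part contributes only lower order terms to an equation for $\Delta H$.

\noindent Step I. \emph{A Carleman estimate.}

For $\tau\geq\lambda\geq1$ put $t=\log|x|$ and $\phi(t)=(\tau/\lambda)e^{-\lambda t}$. Norms in this section are $L^2$ norms.

\begin{lemma}
\label{carleman}
Let $u\in H^1$ and $F,f\in L^2$ be supported in the shell $0\leq t\leq1/\lambda$, with $\Delta u=\dv F+f$. Then, with an absolute constant $C$,
\[
(\lambda/\tau)^{1/2}\big(\|e^\phi\nabla u\|+\tau\|e^\phi u\|\big)\leq C\big(\|e^\phi F\|+\tau^{-1}\|e^\phi f\|\big).
\]
\end{lemma}

\begin{proof}
We work on $\R\times S^2$, whose measure is comparable to Lebesgue measure on the shell. Let $\Lambda=(1/4-\Delta_{S^2})^{1/2}$. On the shell $\psi=-\phi'$ lies in $[\tau/e,\tau]$ and $\psi'=-\lambda\psi$. We extend $\psi$ continuously by constants. Put
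\[
V=e^{\phi+t/2}u,\qquad W=(\partial_t+\psi-\Lambda)V .
\]
Then $(\partial_t+\psi+\Lambda)W=e^{\phi+5t/2}\Delta u$. Integration by parts gives
\[
\|W\|^2=\|\partial_tV\|^2+\|(\psi-\Lambda)V\|^2+\lambda\int\psi|V|^2 ,
\]
and therefore
\begin{equation}
\|\partial_tV\|+\|\Lambda V\|+\tau\|V\|\leq C(\tau/\lambda)^{1/2}\|W\| .
\label{first}
\end{equation}

Let $Z$ be the square integrable solution of $(-\partial_t+\psi+\Lambda)Z=W$. On the eigenspace $\Lambda=\mu$ the solution kernel is bounded by $e^{-(\tau/e+\mu)|t-t'|}$. Hence $\|\partial_tZ\|+\|\Lambda Z\|+\tau\|Z\|\leq C\|W\|$. Pairing the equation for $W$ with $Z$ and integrating the divergence by parts, we find
\[
\|W\|^2=\big(e^{\phi+5t/2}(\dv F+f),Z\big)\leq C\big(\|e^\phi F\|+\tau^{-1}\|e^\phi f\|\big)\|W\| .
\]
With \eqref{first} this proves the lemma.
\end{proof}

\noindent Step II. \emph{Continuation across a sphere.}

Suppose that $E$ vanishes on a ball whose closure lies in the domain. We show that it vanishes on a larger concentric ball. After a translation and a dilation, which multiplies $\eps$ by a constant, the ball is $B_1$.

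The field $H=\curl E$ satisfies $\dv H=0$ and $\curl H=\eps E$. Thus $H\in H^1_{\rm loc}$, $|E|\leq C|\nabla H|$ near $\overline{B_1}$, and $\Delta H=-\curl(\eps E)$. Let $\eps_\tau$ be a mollification of $\eps$ at length $1/\tau$. Near $\overline{B_1}$ we have
\[
|\eps-\eps_\tau|\leq C\tau^{-1/2},\qquad|\nabla\eps_\tau|\leq C\tau^{1/2}.
\]

Take $\lambda$ so large that the shell lies in this neighborhood. Let $\vartheta$ be a smooth radial cutoff equal to one for $t\leq1/(2\lambda)$ and to zero for $t\geq1/\lambda$. Then $u=\vartheta H$ is supported in the shell, and
\begin{align*}
\Delta u={}&-\curl\big(\vartheta(\eps-\eps_\tau)E\big)-\vartheta\,\nabla\eps_\tau\times E-\eps_\tau u\\
&+(\eps-\eps_\tau)\nabla\vartheta\times E+2(\nabla\vartheta\cdot\nabla)H+(\Delta\vartheta)H .
\end{align*}
Each component has the form $\dv F+f$, where
\[
|F|+\tau^{-1}|f|\leq C_1\tau^{-1/2}\big(|\nabla u|+\tau|u|\big)+C_\lambda\big(|H|+|\nabla H|\big)\mathbf 1_{\supp\nabla\vartheta}.
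\]
Here $C_1$ does not depend on $\lambda$ or $\tau$, and $C_\lambda$ does not depend on $\tau$.

We apply Lemma \ref{carleman} and fix $\lambda$ so large that the term containing $C_1$ is absorbed on the left. Since $\phi$ is decreasing, it follows that
\[
\tau^{1/2}\|e^\phi u\|\leq C_2\,e^{\phi(1/(2\lambda))}
\]
with $C_2$ independent of $\tau$. Letting $\tau\to\infty$ gives $H=0$ for $t<1/(2\lambda)$. There $E=\eps^{-1}\curl H$ vanishes as well.

\noindent Step III. \emph{Conclusion.}

Suppose that $E$ vanishes on a ball but not identically. By connectedness there is a ball, with closure in the domain, on which $E$ vanishes and whose boundary meets $\supp E$. This contradicts Step II.

Finally let $\eps$ be constant outside a ball, and let $E\in L^2(\R^3)$ be a solution. Outside that ball the components of $E$ are square integrable solutions of the Helmholtz equation. They vanish there by Rellich's lemma \cite{ColtonKress}, and so $E=0$ everywhere. This completes the proof of Theorem \ref{ucp}.

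\begin{thebibliography}{99}

\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008), 1--50.

\bibitem{Ball} J. M. Ball, Y. Capdeboscq and B. Tsering-Xiao, On uniqueness for time harmonic anisotropic Maxwell's equations with piecewise regular coefficients, \emph{Math. Models Methods Appl. Sci.} 22 (2012), 1250036.

\bibitem{ChenLipton} Y. Chen and R. Lipton, Resonance and double negative behavior in metamaterials, \emph{Arch. Ration. Mech. Anal.} 209 (2013), 835--868.

\bibitem{ColtonKress} D. Colton and R. Kress, \emph{Inverse Acoustic and Electromagnetic Scattering Theory}, 3rd ed., Springer, 2013.

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009), 1417--1436.

\bibitem{Demchenko} M. N. Demchenko, Nonunique continuation for the Maxwell system, \emph{J. Math. Sci.} 185 (2012), 554--566.

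\bibitem{Filonov} N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, \emph{J. Math. Sci.} 106 (2001), 3078--3086.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Hsu} C. W. Hsu, B. Zhen, A. D. Stone, J. D. Joannopoulos and M. Solja\v ci\'c, Bound states in the continuum, \emph{Nat. Rev. Mater.} 1 (2016), 16048.

\bibitem{IP} O. Yu. Imanuvilov and J.-P. Puel, Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems, \emph{Int. Math. Res. Not.} 2003, no. 16, 883--913.

\bibitem{Jeznach} C. Jeznach, preprint on quantitative unique continuation for divergence form equations below Lipschitz regularity.

\bibitem{Kallen} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978), 29--50.

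\bibitem{Kuchment} P. Kuchment, The mathematics of photonic crystals, in \emph{Mathematical Modeling in Optical Science}, SIAM, 2001, 207--272.

\bibitem{Mandache} N. Mandache, On a counterexample concerning unique continuation for elliptic equations in divergence form, \emph{Math. Phys. Anal. Geom.} 1 (1998), 273--292.

\bibitem{Marino} A. Marino and S. Spagnolo, Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}(x)D_j)$ con operatori $\sum D_j(\beta(x)D_j)$, \emph{Ann. Scuola Norm. Sup. Pisa} (3) 23 (1969), 657--673.

\bibitem{Miller} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, \emph{Arch. Ration. Mech. Anal.} 54 (1974), 105--117.

\bibitem{Morame} A. Morame, The absolute continuity of the spectrum of Maxwell operator in a periodic media, \emph{J. Math. Phys.} 41 (2000), 7099--7108.

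\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396; The imbedding problem for Riemannian manifolds, \emph{Ann. of Math.} 63 (1956), 20--63.

\bibitem{NguyenWang} T. Nguyen and J.-N. Wang, Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media, \emph{Proc. Amer. Math. Soc.} 140 (2012), 595--605.

\bibitem{OpenAI} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, github.com/openai/math.

\bibitem{Plis} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, \emph{Bull. Acad. Polon. Sci.} 11 (1963), 95--100.

\bibitem{Silveirinha} M. G. Silveirinha, Trapping light in open plasmonic nanostructures, \emph{Phys. Rev. A} 89 (2014), 023813.

\bibitem{Suslina} T. Suslina, Absolute continuity of the spectrum of periodic operators of mathematical physics, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (2000), 1--13.

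\end{thebibliography}
\end{document}
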